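# Gross–Hopkins duality for higher real K-theories at all heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a Lubin–Tate theory of height $n$ at any prime $p$, and let $G$ be a cyclic $p$-subgroup of the Morava stabilizer group. We prove that the Gross–Hopkins dual of $E$ is $G$-equivariantly $\Sigma^{2-U}E$, where $U$ is a fixed-point-free representation of dimension $n+2$. This determines the dual of $E^{hF}$ for every finite subgroup $F$ when $p$ is odd, and also when $p=2$ and $n\not\equiv2 \pmod 4$. As a consequence, the dualizing object of the $K(n)$-local category has a nontrivial exotic factor whenever $p-1$ divides $n$. Along the way we prove that the action of $G$ on the Lubin–Tate ring is linearizable.

## 1. Introduction

Greenlees and Stojanoska [GS] explain how to pass between Gorenstein duality and Anderson self-duality. They leave open the step they call "more subtle and more interesting": descending duality along a Galois extension whose degree is not invertible. We solve this problem for the higher real K-theories, apart from the quaternion groups at the prime 2.

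Let $\Gamma$ be a formal group of height $n$ over a finite field $k$ of characteristic $p$, and let $E=E(k,\Gamma)$. The Gross–Hopkins dual of $X$ is $I_nX=F(M_nX,I_{\mathbb Q/\mathbb Z})$, the suspended Anderson dual of the monochromatic layer. Nonequivariantly, $I_nE\simeq\Sigma^{-n}E$.

For a finite group $F\subset\operatorname{Aut}(k,\Gamma)$ one has $I_n(E^{hF})\simeq(I_nE)^{hF}$, so the problem is to identify the action on $I_nE$. Gross and Hopkins [HG] found the action on homotopy groups, but this does not suffice when $F$ contains an automorphism of $\Gamma$ of order $p$. The answer was known in these cases:

* heights 1 and 2, through duality for $KO$ and topological modular forms [HS, MR, St];
* height $p-1$, by Barthel, Beaudry and Stojanoska [BBS];
* the group $C_2$ at $p=2$, by Heard, Li and Shi [HLS], following Greenlees and Meier [GM].

Spanier–Whitehead duals are better understood [BGHS, Mo]. They differ from Gross–Hopkins duals by an exotic factor that was unknown in general.

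**Theorem A.** *Let $G\subset\operatorname{Aut}(\Gamma)$ be a nontrivial cyclic $p$-group. Let $U$ be a real representation of dimension $n+2$ on which $G$ acts freely away from $0$. There is a $G$-equivariant equivalence of $E$-modules*
$$I_nE\simeq\Sigma^{2-U}E .$$
*In particular, $I_n(E^{hG})\simeq(\Sigma^{2-U}E)^{hG}$.*

Such a $U$ exists because $n$ is even unless $G=C_2$. Using the known periodicities, the formula recovers the shift $n+4$ of [HLS] and the shift $(p-1)^2$ of [BBS].

**Corollary B.** *Let $F\subset\operatorname{Aut}(k,\Gamma)$ be finite, and suppose a Sylow $p$-subgroup $G$ of $F\cap\operatorname{Aut}(\Gamma)$ is cyclic and nontrivial. An invertible $E$-module $L$ with compatible $F$-action is equivalent to $I_nE$ if and only if $\pi_*L\cong\pi_*I_nE$ as $F$-equivariant $E_*$-modules and $L\simeq\Sigma^{2-U}E$ as $G$-equivariant $E$-modules.*

The Sylow subgroup is cyclic unless $p=2$ and $n\equiv2\pmod4$, when it can be $Q_8$ [He]. **We do not treat $Q_8$.**

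For the Honda formal group, write $I_nS\simeq S^{n^2-n}\otimes S\langle\det\rangle\otimes\mathsf P_n$, with $\mathsf P_n$ in the exotic Picard group $\kappa_n$. It was known that $\mathsf P_n$ is nontrivial for $p=2$ [HLS] and for $n=p-1$ [BGHS].

**Corollary C.** *Let $p$ be odd, let $n=f(p-1)$, and put $a_n=\frac12\big(n+2-f^2(p-1)(p-2)\big)$. If $\mathsf P_n^{\otimes b}$ is trivial, then $p^f\mid a_nb$. In particular, $\mathsf P_n$ is nontrivial, so $\kappa_n\ne0$, for every $f\ge1$. Its order tends to infinity with $f$.*

We also need the action on coefficients. Write $G=\langle\gamma\rangle$ and $|G|=pd$. Let $C\subset G$ have order $p$, and put $\bar G=G/C$. Then $n=fd(p-1)$ for an integer $f$. Put $\operatorname{tr}=\sum_{c\in C}c$ and $\operatorname{Nm}(y)=\prod_{c\in C}cy$.

**Theorem D.** *Over $\bar{\mathbb F}_p$, the ring $E_*$ is $G$-equivariantly a completed localization of the symmetric algebra on $f$ copies of $W(\bar{\mathbb F}_p)[G]/(\operatorname{tr})$ in degree $-2$.*

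This is the cyclic case of a conjecture of Hopkins that underlies the odd-primary program of Hill, Hopkins and Ravenel; see [BR, OA]. Proofs were available at height $p-1$ (Hopkins–Miller, see [Na]), for $p=2$ [BHSZ], and for $C_9$ at height 6 [OA].

**Method.** At odd primes no analogue of Real bordism with a reduction theorem in the sense of [HHR] is available; compare [HSW]. We construct only what would be its $C$-geometric fixed points. Section 3 shows that the generators of the dual Steenrod algebra give coordinates on the filtered $C$-Tate construction of $E$. Section 5 uses these coordinates to compare that construction with topological Hochschild homology of $\mathbb F_p$ with coefficients. Duality then follows from a nonvanishing statement proved in Section 4.

### Conventions

Everything is $p$-local, and $\mathbb Z$ means $\mathbb Z_p$. We write $\mathbb F=H\mathbb F_p$, $\mathbb F^e=\mathbb F\otimes\mathbb F$ and $w_i=2(p^i-1)$. The real regular representation of a group $H$ is $\rho_H$. Actions are Borel, except in Section 4. We put $NX=X^{\otimes\bar G}$. The $t$-connective cover of $X$ is $X\langle t\rangle$, and $X[a,b]$ is its Postnikov section.

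A filtered spectrum has maps $\tau:X_{t+1}\to X_t$, and we call $t$ the *weight*. Thus $(X/\tau^r)_t=X_t/X_{t+r}$ and $\operatorname{gr}X=X/\tau$. The *leading term* of a class is its image in $\operatorname{gr}X$. A graded spectrum is filtered by its sums of weights $\ge t$.

For a spectrum $X$ with $C$-action, put $(\mathcal TX)_t=X\langle t\rangle^{tC}$. This filtration is complete, and
$$\pi_j\operatorname{gr}^t\mathcal TX=\hat H^{t-j}(C;\pi_tX).$$
We have $\pi_*\mathbb Z^{tC}=\mathbb F_p[\sigma^{\pm1}]$ with $|\sigma|=2$. An element $y$ with $\operatorname{tr}y=0$ defines an odd Tate class $[y]$. We suppress powers of $\sigma$ that are forced by degree.

Suppose an $\mathbb E_1$-ring, possibly filtered, has graded-commutative homotopy, and $I$ is an ideal generated by finitely many even homogeneous elements. Ore localization [Lu, §7.2.3] gives the stable Koszul complex $\Gamma_IX\to X$ of any module $X$. This is the universal map from a module with $I$-power torsion homotopy. It commutes with restriction of scalars, and it is equivariant for actions preserving $I$.

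The *socle* of a module over a graded local ring is the annihilator of the maximal ideal.

## 2. The action on the Lubin–Tate ring

Let $J=\mathbb Z[C]/(\operatorname{tr})$, with generator $x$. Write $\mathbb F_p\langle h,\delta\rangle$ for $\Lambda(h)\otimes\mathbb F_p[\delta]$ if $p$ is odd, and for $\mathbb F_2[h]$ with $\delta=h^2$ if $p=2$.

**Lemma 2.1.** *We have $\hat H^*(C;\operatorname{Sym}J)=\mathbb F_p[\sigma^{\pm1}]\otimes\mathbb F_p\langle[x],\operatorname{Nm}x\rangle$. The Künneth formula over $\mathbb F_p[\sigma^{\pm1}]$ holds for the modules $\operatorname{Sym}^aJ$.*

*Proof.* Multiplication by $\operatorname{tr}x$ gives an exact sequence
$$0\to\operatorname{Sym}^{a-1}\mathbb Z[C]\to\operatorname{Sym}^a\mathbb Z[C]\to\operatorname{Sym}^aJ\to0.$$
The monomials other than powers of $\operatorname{Nm}x$ are permuted freely, which gives the first claim. These modules lie in the thick subcategory generated by $\mathbb Z$ and $\mathbb Z[C]$, on which the Tate construction is monoidal. ∎

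Let
$$A=\operatorname{Sym}\Big(\bigoplus_{i=1}^f\mathbb Z[G]/(\operatorname{tr})\cdot x_i\Big),\qquad |x_i|=w_i .$$
This is a polynomial ring on $n$ variables. It is a tensor product of $fd$ copies of $\operatorname{Sym}J$, so it has an $\mathbb N^{fd}$-grading whose coordinates $G$ permutes.

Call an element of $A[1/p]$ *admissible* if each of its multidegrees is congruent modulo $p$ to a standard basis vector. By Lemma 2.1, $\hat H^0(C;A)$ vanishes in these multidegrees.

**Proposition 2.2.** *There is a graded formal group law over $A$, with logarithm $\ell=\sum\ell_iX^{p^i}$, such that $c_g=\ell^{-1}\circ g\ell$ lies in $A[[X]]$ for every $g\in G$. Moreover $(\gamma-1)\ell_1=x_1$, and for $i\le f$,*
$$c_\gamma\equiv X+x_iX^{p^i}\pmod{Gx_1,\dots,Gx_{i-1},\,X^{p^i+1}}.\tag{2.1}$$

*Proof.* Let $\mathrm{Fr}$ be the endomorphism of $A$ raising a set of multihomogeneous polynomial generators to their $p$th powers. Given $\ell$ with $\ell_0=1$, define elements $s_i$ and an operator $\mathcal D$ by
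$$\ell_i=\sum_{j=1}^is_j\mathrm{Fr}^j(\ell_{i-j}),\qquad \mathcal D\phi=\phi-\sum_js_j(\mathrm{Fr}^j\phi)(X^{p^j}).$$
If all $ps_j$ lie in $A$, Hazewinkel's functional equation lemma [Ha, §2.2] gives two conclusions. First, $\ell$ is the logarithm of a law over $A$. Second, a series $c$ without constant term is integral if and only if $\mathcal D(\ell\circ c)$ is. This also holds modulo powers of $X$.

The coefficient of $X^{p^i}$ in $\mathcal D(g\ell)$ is
$$e_i(g)=(g-1)\ell_i-a_i(g),\qquad a_i(g)=\sum_{0<j<i}s_j\mathrm{Fr}^j\big((g-1)\ell_{i-j}\big).$$
We inductively choose admissible $\ell_i$ of degree $w_i$ with $\operatorname{tr}\ell_i=0$ and all $e_i(g)\in A$. These conditions imply that $s_i$ is admissible and that $ps_i=-\sum_{c\in C}e_i(c)$ lies in $A$.

Suppose this has been done below $i$, and provisionally choose $\ell_i$ so that $s_i=0$. By Hazewinkel's lemma, $c_g$ is integral below degree $p^i$, and its coefficient in that degree is $e_i(g)$ modulo $A$. Since $c_{gg'}=c_g\circ g(c_{g'})$, the function $e_i$ is a 1-cocycle modulo $A$. Hence so is $a_i$. Therefore
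$$\operatorname{tr}a_i(\gamma)\equiv\sum_{c\in C}\big(a_i(c\gamma)-a_i(c)\big)=0\pmod A,$$
where the equality uses $\operatorname{tr}\ell_j=0$ for $0<j<i$.

Thus $\operatorname{tr}a_i(\gamma)$ is an admissible $C$-invariant element of $A$. It equals $\operatorname{tr}b$ for some $b\in A$ with the same multidegrees. The operator $\gamma-1$ is invertible on the kernel of $\operatorname{tr}$ in $A[1/p]$, so we can redefine
$$\ell_i=(\gamma-1)^{-1}\big(a_i(\gamma)-b+x_i\big),$$
where $x_i=0$ for $i>f$. Then $e_i(\gamma)=x_i-b\in A$, and the cocycle condition gives $e_i(g)\in A$ for all $g$. Formula (2.1) holds because $a_i(\gamma)$ and $b$ involve only earlier variables. ∎

Let $\hat A$ be the graded completion of $A[x_f^{-1}]$ at
$$\mathfrak m=(p,\ gx_i\ (i<f),\ gx_f-x_f).$$

**Proof of Theorem D.** Specialize all $gx_f$ to $1\in\mathbb F_p$ and the other generators to $0$. This gives a law $\Gamma_0$ over $\mathbb F_p$ on which $\gamma$ acts by $X+X^{p^f}+\cdots$. The additive law has no automorphism of order $p$, so $\Gamma_0$ has finite height $n'$. If $\gamma$ acts with order $pd'$, then $(\gamma-1)^{d'(p-1)}$ is a unit multiple of $p$ in $\operatorname{End}\Gamma_0$. Hence $n'=fd'(p-1)\le n$.

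Consider first-order lifts of $\Gamma_0$, modulo strict isomorphisms reducing to the identity. They form a vector space of dimension $n'$: the Lubin–Tate tangent space together with one scaling direction. The $n$-dimensional tangent space of $A/p$ at our point maps to this space, and the kernel is $G$-stable.

If the kernel is nonzero, it contains a nonzero fixed vector. Such a vector has the form $gx_i\mapsto b_i\epsilon$ for $i<f$ and $gx_f\mapsto1+b_f\epsilon$. By rigidity of homomorphisms in finite height, the resulting series $c_\gamma$ is strictly conjugate to its constant lift. It therefore begins $X+X^{p^f}$. Now (2.1) gives $b_1=\dots=b_f=0$, a contradiction.

So $n'=n$, the action of $G$ is faithful, and the tangent map is bijective. For $k\supset\mathbb F_{p^f}$ it follows that, equivariantly,
$$\pi_*E(k,\Gamma_0)=W(k)\,\hat\otimes\,\hat A[u]/(u^{p^f-1}-x_f),\qquad|u|=2.\tag{2.2}$$

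Over $\bar{\mathbb F}_p$, any pair $(\Gamma,G)$ is isomorphic to $(\Gamma_0,G)$ if we allow a field automorphism. This follows from Lazard's theorem and Skolem–Noether, since conjugation by the Frobenius endomorphism is induced by a field automorphism.

Finally, the elements $x_i\operatorname{Nm}(u)^{-p^{i-1}}$ have degree $-2$ and trace zero. The operator $\operatorname{tr}$ kills the cotangent space at the closed point, so $d\operatorname{Nm}(u)$ vanishes there. The orbits of these elements are therefore again coordinates. ∎

Take $k=\mathbb F_{p^f}$ in (2.2). The group $H=k^\times\rtimes\operatorname{Gal}(k/\mathbb F_p)$ acts and commutes with $G$. Put
$$R=E(k,\Gamma_0)^{hH}.$$
This is an $\mathbb E_\infty$-ring with $G$-action. Its homotopy $\pi_*R=\hat A$ lies in degrees divisible by $2p-2$. The map $R\to E(k,\Gamma_0)$ has a $G$-equivariant $R$-linear retraction: multiply by an element of $W(k)$ of $H$-trace one, and then transfer.

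Let $\mathfrak a\subset\hat A$ be generated by all $\gamma y-y$. Since $\operatorname{tr}x_f=0$, it contains $p$. The quotient $\hat A/\mathfrak a$ is the graded completion of $\mathbb F_p[x_1,\dots,x_{f-1},x_f^{\pm1}]$. Put $\mathfrak a_i=\mathfrak a+(x_1,\dots,x_{i-1})$.

We need one power operation calculation. Orient $R$ by the coordinate $X$, and let $z$ be the Euler class on $BC_p$. For $1\le i<f$, the series $[p](z)/z$ vanishes modulo $(\mathfrak a_{i+1},z^p)$. So the total $p$th power operation gives a ring homomorphism
$$\Psi:\hat A\to(\hat A/\mathfrak a_{i+1})[z]/z^p,\qquad\Psi(y)=y^p+\theta(y)z^{p-1}.$$

**Lemma 2.3.** *If $y$ is a unit multiple of $x_i$ modulo $\mathfrak a_i$, then $\theta(y)$ is a unit multiple of $x_{i+1}$ modulo $\mathfrak a_{i+1}$.*

*Proof.* On $R^*\mathbb{CP}^\infty$, the element $\gamma$ sends $X$ to $c(X)=c_\gamma^{-1}(X)=\sum b_jX^{j+1}$. Modulo $\mathfrak a_{i+1}$ this series is $X-x_{i+1}X^{p^{i+1}}+\cdots$. Hence $\gamma$ fixes $z$ and the relevant Thom classes modulo $(\mathfrak a_{i+1},z^p)$. Naturality of power operations gives $\Psi(\mathfrak a)=0$.

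Apply the same naturality to $R^{\mathbb{CP}^\infty_+}$, and put $\psi(X)=\Psi(X)$. We obtain
$$\psi(c(X))=\sum_j\Psi(b_j)\psi(X)^{j+1}.$$
Here $\psi\equiv X^p\pmod z$, and the linear coefficient of $\psi$ is the Euler class $(p-1)!\,z^{p-1}$. Subtract $\psi(X)$ and reduce modulo $X^{p^{i+1}+1}$:
$$x_{i+1}z^{p-1}X^{p^{i+1}}=\sum_{0<j<p^i}\theta(b_j)z^{p-1}X^{p(j+1)} .$$
Thus $\Psi(b_j)=0$ for $0<j<p^i-1$, and so $\Psi(\mathfrak a_i)=0$. Also $\Psi(b_{p^i-1})=x_{i+1}z^{p-1}$. The claim follows because $b_{p^i-1}\equiv-x_i$ modulo $\mathfrak a_i$. ∎

## 3. Coordinates from the dual Steenrod algebra

### 3.1. The ring $P$

Put $q=p^{i-1}$. The free $\mathbb E_2$-ring on a class $h_i$ of degree $2q-1$ is graded by length, and its length $p$ part is the Moore spectrum $S^{2pq-2}\cup_pe^{2pq-1}$.

For a class $h$ of degree $2q-1$ in an $\mathbb E_2$-ring, the bottom cell defines $\beta Qh$. Given a nullhomotopy of $p$, the top cell defines $Qh$. In an $\mathbb E_\infty$-$\mathbb F$-algebra these are, up to units, the Dyer–Lashof operations $\beta Q^q$ and $Q^q$. For $p=2$ they are the square and $Q^{2q}$.

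The bar construction of this free $\mathbb E_2$-ring is the free $\mathbb E_1$-ring on $S^{2q}$. So it has an $\mathbb E_1$-cell structure with one cell of dimension $2qj-1$ in each length $j\ge1$ [GKR, §11]. Let $P_i$ consist of the cells with $j<p$. Its homology is Ext over a truncated polynomial algebra of height $p$:
$$H_*(P_i;\mathbb F_p)=\mathbb F_p\langle h_i,\delta_i\rangle,$$
where $\delta_i$ is a unit multiple of $\beta Qh_i$. Each length component of $P_i$ is a sphere or zero.

Give $h_i$ weight $w_i$. Then $\delta_i$ has degree $w_i$ and weight $pw_i$. Put
$$P=\bigotimes_{i\ge1}P_i,\qquad P_{\le m}=\bigotimes_{i\le m}P_i.$$
Write $|P|$ for $P$ placed entirely in weight zero. There is a canonical filtered map $|P|\to P$.

The bar construction shows that $P$ has one $\mathbb E_1$-cell for each $j\ge1$. If $j=\sum a_ip^{i-1}$ with $0\le a_i<p$, this cell has
$$\text{dimension }2j-1\quad\text{and}\quad\text{weight }\sum a_iw_i\le2pj-2.\tag{3.1}$$

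By Steinberger [BMMS, III.2], the conjugate Milnor generators of $\pi_*\mathbb F^e$ satisfy $Q\bar\tau_{i-1}=\bar\tau_i$ and $\beta Q\bar\tau_{i-1}=\bar\xi_i$, up to units. For $p=2$, read $\bar\xi_i,\bar\xi_i^2$ in place of $\bar\tau_{i-1},\bar\xi_i$. We obtain an $\mathbb E_1$-equivalence
$$\mathbb F\otimes|P|\simeq\mathbb F^e,$$
normalized by $h_i\mapsto\bar\tau_{i-1}$ and $\delta_i\mapsto\bar\xi_i$. With $\delta_0=1$, Milnor's coproduct is
$$\delta_j\mapsto\sum_{i=0}^j\delta_i\otimes\delta_{j-i}^{p^i},\qquad h_j\mapsto1\otimes h_j+\sum_{i=1}^jh_i\otimes\delta_{j-i}^{p^{i-1}}.\tag{3.2}$$

### 3.2. Orienting the Tate construction

By [NS, Cor. IV.4.13], there is a circle-equivariant $\mathbb E_\infty$-equivalence
$$\mathrm{THH}(\mathbb F)\simeq\mathbb Z^{tC}\langle0\rangle.\tag{3.3}$$
In particular, there is an $\mathbb E_\infty$-map $\mathbb F\to\mathbb Z^{tC}$. Define
$$B=R\langle0\rangle\times_{\pi_0R}\mathbb Z,\qquad\mathcal U=\mathcal TB\times_{\mathbb Z^{tC}}\mathbb F .$$
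The filtered $\mathbb E_\infty$-ring $\mathcal U$ has $\operatorname{gr}^0\mathcal U=\mathbb F$, and $\mathcal U_t=(\mathcal TR)_t$ for $t\ge1$.

Since $\gamma$ is a $C$-equivariant automorphism of $B$ over $\mathbb Z$, it induces an automorphism of $\mathcal U$ over $\mathbb F$. The map $\mathcal U\to\mathcal TR$ intertwines this automorphism with the residual action of $\gamma\in\bar G$.

**Lemma 3.1.** *We have $p=0$ in $\pi_0\mathcal U_0$.*

*Proof.* For the sphere $S$ with trivial action, $p$ lifts uniquely to $\tilde p\in\pi_0(\mathcal TS)_1$. We show that $\tilde p$ vanishes in $(\mathcal TR)_1$.

Put $w=w_f$. Let $Z$ be the pullback of $R\langle w\rangle$ along the map $J\to\pi_wR$ sending $x$ to $x_f$. The Tate diagonal gives a map of spectra $\Delta:Z\to(D_pZ)^{tC}$. Here $D_p$ is the extended power, and $C$ acts through $Z$. We have $\Delta(cx)=\Delta(x)$ for $c\in C$. Therefore $p\Delta(x)=\Delta(\operatorname{tr}x)=0$.

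So $\tilde p\Delta(x)$, which has weight $pw+1$, is a boundary from
$$\pi_{w+1}\operatorname{gr}^{pw}\mathcal T(D_pZ)=\hat H^{\rm odd}(C;\operatorname{Sym}^pJ)=0.$$
The image of $\Delta(x)$ in $\mathcal TR$ has leading term $\operatorname{Nm}(x_f)$, so it is a unit. Hence $\tilde p$ maps to zero. ∎

By the Hopkins–Mahowald theorem, $\mathbb F$ is the free $\mathbb E_2$-ring with a nullhomotopy of $p$ (see [AB]). Choose an $\mathbb E_2$-map $\eta:\mathbb F\to\mathcal U_0$, and use it to define $Q$. We obtain an $\mathbb E_2$-map
$$(\eta,\gamma\eta):\mathbb F^e\to\mathcal U_0.$$

**Lemma 3.2.** *The image of $h_1$ lifts to weight $w_1$. Its leading term is $[y]$, where $y$ is a unit multiple of $x_1$ modulo $\mathfrak a$.*

*Proof.* The image of $h_1$ is the difference of the nullhomotopies of $p$ given by $\eta$ and $\gamma\eta$. Let $V$ be the fibre of $S\langle1\rangle\to B\langle1\rangle$. Its bottom homotopy group is
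$$\pi_{2p-3}V=\pi_{2p-2}R+\mathbb Z\ell_1,$$
because $\alpha_1$ is represented by $v_1/p=\ell_1$.

The map $\eta$ lifts $\tilde p$ to $V^{tC}$. The leading term of this lift is $[e\ell_1+y_0]$, with $e\in\mathbb Z$ and $y_0\in\pi_{2p-2}R$. The coefficient $e$ is a unit. Indeed, $\tilde p$ has nonzero leading term in weight $2p-3$, since $p$ is detected by $v_1z^{p-1}$ in $BP^{tC}$.

As $\gamma$ acts trivially on $S$, the map $\gamma-1$ on $V$ factors through $\Sigma^{-1}B\langle1\rangle$. It sends our lift to the difference of the two nullhomotopies. Thus $y=\pm(ex_1+(\gamma-1)y_0)$. ∎

**Lemma 3.3.** *Put $q=p^{i-1}$, $w=w_i$ and $w'=w_{i+1}=pw+2p-2$. Let $h\in\pi_{2q-1}\mathcal U_w$ have leading term $[y]$.*

1. *The class $\beta Qh$, of weight $pw$, has leading term a unit multiple of $\operatorname{Nm}y$.*
2. *The class $Qh$ lifts from weight $pw$ to weight $w'$.*
3. *Suppose $i<f$ and $y$ is a unit multiple of $x_i$ modulo $\mathfrak a_i$. Then the lift can be chosen with leading term $[y']$, where $y'$ is a unit multiple of $x_{i+1}$ modulo $\mathfrak a_{i+1}$.*

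*Proof.* **A universal example.** Let $Y$ be the cofibre of the transfer
$$S^{2q\rho_C-2}\to C_+\otimes S^{2q\rho_C-2}.$$
Nonequivariantly it is a wedge of $w$-spheres, with $\pi_wY=J$.

Let $Z$ be a $w$-connective $C$-spectrum, and put $Z'=\Sigma^{2-2q\rho_C}Z$. The spectrum of equivariant maps $Y\to Z$ is the fibre of the composite $Z'\to Z'_{hC}\to Z'^{hC}$. It maps to $\Sigma^{-1}Z'^{tC}$ with connective fibre. This gives a natural surjection $[Y,Z]^C\to\pi_{2q-1}Z^{tC}$.

So $h$ is the image of a universal class $h_Y$ under a map $Y\to B$ sending $x$ to $y$. The classes $\beta Qh$ and $Qh$ come from $X^{tC}$, where $X=B\otimes D_pY$.

**Part 1.** The class $h_Y$ gives a map of algebras graded by length,
$$\mathbb Z^{tC}\otimes P_i\to\big((\Sigma^{jw}\operatorname{Sym}^jJ)^{tC}\big)_{j\ge0}.$$
By Lemma 2.1 it is an equivalence in lengths below $p$. Both bar constructions vanish in length $p$. On the left this holds by construction, and on the right it holds because $\Lambda^pJ=0$. So the map is also an equivalence in length $p$, which proves part 1.

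**Part 2.** Through degree $w'$, the only nonzero integral homology groups of $D_pY$ are $\operatorname{Sym}^pJ$ in degree $pw$ and $J/p$ in degree $w'-1$. These are also the homotopy groups of $X$ below degree $w'$.

Attach one free $C$-orbit of $B$-module cells to kill $J/p$, and call the result $X'$. The map $X\to B$ extends over $X'$ because $B$ is even. Since $\hat H^{\rm odd}(C;\operatorname{Sym}^pJ)=0$, the class $Qh_Y$ lifts to $X'\langle w'\rangle^{tC}$. This proves part 2.

**Part 3.** Let $[x']$ be the leading term of this lift. There is a surjection
$$\pi_{w'}X'\to\pi_{w'}(\mathbb Z\otimes_BX')=(p,\operatorname{tr})\subset\mathbb Z[C].$$
Its kernel is $\pi_{2p-2}B\cdot\pi_{pw}X'$, which maps into the ideal $(Cy)\subset\hat A$. Since $\operatorname{tr}x'=0$, the image of $x'$ is $\alpha(p-\operatorname{tr})$ for some $\alpha\in\mathbb Z[C]$. We evaluate $p$ and $\operatorname{tr}$ in $\hat A/\mathfrak a_{i+1}$, and then show that $\alpha$ has unit augmentation.

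The element $p$ is represented, up to units, by the $w'$-cell of $D_pS^w$ minus $p$ times the new cell. It therefore maps to a unit multiple of $\theta(y)$.

The element $\operatorname{tr}$ maps to a $C$-invariant element of $\hat A/(Cy)$ of degree $w'\equiv-2\pmod{2p}$. Let $\zeta$ be a primitive $pd$-th root of unity, and let $O$ be the graded completion of $\mathbb Z[\zeta][x_1,\dots,x_{f-1},x_f^{\pm1}]$. Map $\hat A$ equivariantly to $O$ by $\gamma^ax_j\mapsto\zeta^ax_j$. Then $O/(1-\zeta)=\hat A/\mathfrak a$. By the hypothesis on $y$, the ring $O/y$ is torsion-free. The group $C$ acts on its degree $w'$ part by a nontrivial character, so our invariant element vanishes there. Hence it vanishes modulo $\mathfrak a_{i+1}$.

Suppose $p$ divides the augmentation of $\alpha$. Then $\alpha(p-\operatorname{tr})$ is zero in the Tate cohomology of the module $(p,\operatorname{tr})$. We rule this out with a test example.

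Let $T$ be a circle with trivial action to which $p$ freely permuted discs are attached. Consider the even $B$-algebra $R'=\mathbb Z[u^{\pm1}]^{T_+}$. It splits equivariantly into its homotopy groups, so $\tau$ is injective on $\pi_*\mathcal TR'$. Restriction to the fixed circle identifies $R'^{tC}$ with $(\mathbb Z[u^{\pm1}]^{tC})^{S^1_+}$.

The fundamental class $h_0$ of the circle has degree $-1$ and weight $-2$, and it satisfies $Q^0h_0=h_0$. The class $v=(u^p\sigma^{1-p})^q$ has degree $2q$ and weight $2pq$. Thus $h_0v$ is the image of $h_Y$ under a map $Y\to R'$. The Cartan formula gives
$$Q(h_0v)=h_0v^p,$$
which has nonzero leading term in weight $w'$. But $\pi_{w'}X'\to\pi_{w'}R'$ factors through $(p,\operatorname{tr})$, a contradiction.

So $y'$ is a unit multiple of $\theta(y)$ modulo $\mathfrak a_{i+1}$, and Lemma 2.3 finishes the proof. ∎

Put $K=\pi_*\operatorname{gr}\mathcal TR=\hat H^*(C;\hat A)$. By Lemma 2.1 and flatness of completion over the invariants, $K$ is a completed localization of
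$$\mathbb F_p[\sigma^{\pm1}]\otimes\bigotimes_{g\in\bar G,\ i\le f}\mathbb F_p\langle g[x_i],g\operatorname{Nm}x_i\rangle.$$
It is a bigraded local ring. Its graded residue field $\Bbbk$ is $\mathbb F_p[\sigma^{\pm1},(\operatorname{Nm}x_f)^{\pm1}]$, with $[x_f]$ adjoined if $p=2$.

Let $\Omega(K)$ be the fibre at the closed point of the continuous differentials over $\mathbb F_p[\sigma^{\pm1}]$. It is free over $\Bbbk[\bar G]$ on the $d[x_i]$ and $d\operatorname{Nm}x_i$. When $p=2$, omit the differentials of the squares $\operatorname{Nm}x_i$ and $\delta_i$, here and below.

**Proposition 3.4.** *The map $(\eta,\gamma\eta)$ lifts to a filtered $\mathbb E_1$-map $\mathbb F\otimes P\to\mathcal U$. In $\Bbbk$, the class $\delta_i$ is zero for $i<f$ and a unit for $i=f$. The $dh_i$ and $d\delta_i$ with $i\le f$ form a $\Bbbk[\bar G]$-basis of $\Omega(K)$.*

*Proof.* Lemmas 3.2 and 3.3 lift each $h_i$ to weight $w_i$. These lifts define maps from the filtered free $\mathbb E_2$-rings. Restricting to the $P_i$ and multiplying gives the required map.

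For $i\le f$, the leading terms of $h_i$ and $\delta_i$ are $[y_i]$ and a unit multiple of $\operatorname{Nm}y_i$, where $y_i$ is a unit multiple of $x_i$ modulo $\mathfrak a_i$. Let $\bar y_i$ be its image in $\hat A/\mathfrak a$. The matrix $(\partial\bar y_i/\partial x_j)$ is triangular and invertible at the closed point.

Since $\Bbbk[\bar G]$ is local, it suffices to check the basis claim on $\bar G$-coinvariants. For $p=2$ it is immediate, since $K$ is $\hat A/2$ with $\sigma^{\pm1}$ adjoined.

Let $p$ be odd. The map $\operatorname{Nm}:\hat A\to K$ is a ring homomorphism, so the matrix of the $d\operatorname{Nm}y_i$ has entries $(\partial\bar y_i/\partial x_j)^p$. For the odd classes, write
$$[y_i]=\sum_{g,j}\phi_{gj}\,g[x_j]+(\text{products of at least three odd classes}),$$
where the $\phi_{gj}$ are series in the norms. Restriction to $\hat H^*(C;\hat A/\mathfrak a)$ kills the products and gives $\bar y_i=\sum\bar\phi_{gj}x_j$. Each $\bar\phi_{gj}$ is a series in $p$th powers. Hence $\sum_g\bar\phi_{gj}=\partial\bar y_i/\partial x_j$, and the matrix of the $d[y_i]$ is invertible too. ∎

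## 4. A nonvanishing theorem in topological Hochschild homology

For an $\mathbb E_1$-ring $\Lambda$, place copies of $\Lambda$ at the vertices of a $d$-gon and copies of $\Lambda\otimes\Lambda^{\rm op}$ on its edges. This makes $N\Lambda$ a $\bar G$-equivariant right module over $N(\Lambda\otimes\Lambda^{\rm op})$. For an $\mathbb F^e$-module $M$, put
$$\mathcal W(M)=N\mathbb F\otimes_{N\mathbb F^e}NM .$$
Then $\mathcal W(\mathbb F)=\mathrm{THH}(\mathbb F)$.

**Proposition 4.1.** *Suppose $\pi_*M$ is finite and concentrated in degrees $\le0$, with $\pi_0M=\mathbb F_p$. For all large $\nu$, the image of $\sigma^{p^\nu-1}$ under*
$$\pi_*\mathrm{THH}(\mathbb F)\to\pi_*\mathcal W(M)\xrightarrow{\ \rm transfer\ }\pi_*\mathcal W(M)^{h\bar G}$$
*is nonzero.*

*Proof.* Interpret $N$ as the norm of [HHR], so that $\mathcal W(M)$ is a genuine $\bar G$-spectrum. On $\mathrm{THH}=\mathrm{THH}(\mathbb F)$ this is the usual genuine structure [ABG+]. We use the following results of Hesselholt and Madsen [HM, §5] for subgroups $H\subset\bar G$:

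* $\pi_*^H\mathrm{THH}=\mathbb Z/(p|H|)[\sigma]$, with generators compatible under restriction;
* the transfer from the trivial group is injective;
* $\mathrm{THH}^H\to\mathrm{THH}^{hH}$ is an isomorphism on homotopy in nonnegative degrees.

Suppose $M$ lies in degrees $[-b,0]$. It is then a module over the $\mathbb E_\infty$-ring $\mathbb F^e[0,b]$. So $\mathcal W(M)$ is a module over $D=\mathcal W(\mathbb F^e[0,b])$.

The norm of the Postnikov filtration gives $D$ a finite multiplicative filtration with $\operatorname{gr}^0D=\mathrm{THH}$. The associated spectral sequence is killed by $pd$. By the Leibniz rule, $\sigma^{p^\nu}$ lifts to some $\tilde\sigma\in\pi_*^{\bar G}D$ for all large $\nu$.

Likewise, the Postnikov filtration of $M$ gives a finite filtration of $\mathcal W(M)$ by $D$-modules. By the distributive law for norms, its first term is $\mathrm{THH}$, and its other quotients are sums of modules
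$$\mathrm{THH}\otimes\bar G_+\wedge_HS^{-j\rho_H},\qquad j>0.$$

Now reduce modulo $\tilde\sigma$. All fixed points of $\mathrm{THH}/\sigma^{p^\nu}$ lie in degrees $\le2p^\nu-2$. The same is therefore true of the displayed quotients modulo $\tilde\sigma$. It follows that
$$\pi^{\bar G}_{2p^\nu-2}\mathrm{THH}\to\pi^{\bar G}_{2p^\nu-2}\big(\mathcal W(M)/\tilde\sigma\big)$$
is injective. So the transfer of $\sigma^{p^\nu-1}$ is nonzero in $\pi_*^{\bar G}\mathcal W(M)$.

The same finite filtration shows that the fixed points and homotopy fixed points of $\mathcal W(M)$ agree in high degrees. ∎

## 5. Proof of Theorem A

Fix $r\ge1$, and choose $m\ge f$ with $w_{m+1}\ge r$. Define the filtered $\bar G$-spectrum
$$\Phi=N\mathbb F\otimes_{N|P|}NP_{\le m},$$
using $|P|\to\mathbb F^e$ and $|P|\to P\to P_{\le m}$. Since $\mathbb F^e\otimes_{|P|}S=\mathbb F$, we have
$$\operatorname{gr}\Phi=\mathrm{THH}(\mathbb F)\otimes NP_{\le m}.$$

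### 5.1. Comparing $\Phi$ with the Tate construction

The spectrum $\Phi$ has $m$ orbits of pairs of variables, while $K$ has $f$. We adjoin the missing variables. Put
$$P'=P_{\le m-f},\qquad\mathcal O=\mathcal TR\otimes N(P'\otimes P'^{\rm op}).$$
Let $\mathcal T'$ be the $\mathcal O$-module $\mathcal TR\otimes NP'$, completed with respect to the weights in $NP'$. Then $K'=\pi_*\operatorname{gr}\mathcal T'$ is the complete local ring $K\hat\otimes H_*(NP')$.

**Proposition 5.1.** *There are an equivariant filtered $\mathbb E_1$-map $NP\to\mathcal O$ and an equivariant $NP_{\le m}$-linear map $\Phi/\tau^r\to\mathcal T'/\tau^r$. On associated gradeds, the latter factors as*
$$\mathrm{THH}(\mathbb F)\otimes NP_{\le m}\to\mathbb Z^{tC}\otimes NP_{\le m}\to\operatorname{gr}\mathcal T',$$
*where the first map comes from (3.3). The second map identifies $K'$ with the completion of $\pi_*(\mathbb Z^{tC}\otimes NP_{\le m})[\delta_f^{-1}]$ at a homogeneous ideal*
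$$I=(g\delta_i-c_i\delta_f^{\,b_i}\ :\ g\in\bar G,\ i\le m).$$
*Here $c_i$ and $b_i\ge1$ are integers, $c_i=0$ for $i<f$, and $c_f=b_f=1$.*

*Proof.* **Changing the orientation.** The right unit gives an $\mathbb E_1$-map
$$\mathbb F\to\mathbb F^e\simeq\mathbb F\otimes|P|\to\mathbb F\otimes P'.$$
Tensoring it with its opposite gives
$$\mathbb F^e\to\mathcal B:=P'\otimes(\mathbb F\otimes P)\otimes P'^{\rm op}.$$

The restriction to $|P|$ lifts to a filtered map $P\to\mathcal B$. Indeed, every monomial of $\pi_*\mathcal B$ of degree $2j-1$ has weight at least $2pj-2$. For a cell (3.1) of weight $t$, the obstruction group $\pi_{2j-1}(\mathcal B_0/\mathcal B_t)$ is therefore zero. Composing with Proposition 3.4 gives $NP\to N\mathcal B\to\mathcal O$.

**The comparison map.** Apply $\mathbb F\to\mathbb F\otimes P'\to\mathcal U\otimes P'$ at each vertex, and then multiply along $N\mathcal U\to\mathcal TR$. This gives $N\mathbb F\to\mathcal T'$.

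The copy of $\mathcal U\otimes\mathcal U$ on an edge acts on the target through $(1,\gamma):\mathcal U\otimes\mathcal U\to\mathcal U$, because $\mathcal U\to\mathcal TR$ commutes with $\gamma$. So our map is linear over $N\mathbb F^e\to N\mathcal B\to\mathcal O$. It extends to
$$N\mathbb F\otimes_{N|P|}NP\to\mathcal T'.$$
Since $w_{m+1}\ge r$, the rings $P/\tau^r$ and $P_{\le m}/\tau^r$ agree in weight zero. Thus $|P|\to P/\tau^r$ factors through $P_{\le m}/\tau^r$, and we obtain $\Phi/\tau^r\to\mathcal T'/\tau^r$.

In weight zero on associated gradeds, the map factors through a map $N\mathbb F\otimes_{N\mathbb F^e}N\mathbb F\to\mathbb Z^{tC}$. This is determined by $\mathbb F\to\mathbb Z^{tC}$ and by the homotopy $\gamma\simeq\mathrm{id}$ coming from the trivial action on $\mathbb Z$. Embed $G$ in the circle by $\gamma\mapsto e^{2\pi i/pd}$. Then that homotopy is rotation along the arc from $1$ to $\gamma$. So the map is (3.3), and linearity gives the stated factorization.

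**The completion.** Denote the generators of $P'$ by $z_i$ and $\varepsilon_i$, corresponding to $h_i$ and $\delta_i$, and set them to zero for $i>m-f$. In the group law (3.2), the map $\mathbb F^e\to\mathcal B$ replaces a point $a$ by $z^{-1}a\,\gamma(z)$. Let $h'_j,\delta'_j\in K'$ be the images of the generators of $P$.

At the closed point, $\delta_j'$ has the same value as $\delta_j$. By bidegree, this value is a scalar multiple of a positive power of $\delta_f$. These values define $I$, and the residue fields of the two local rings agree.

Differentiating (3.2) at the closed point gives
$$dh'_j=dh_j+(\gamma-1)dz_j-\sum_{1\le i\le j-f}\delta_{j-i}^{p^{i-1}}dz_i,$$
$$d\delta'_j=d\delta_j+(\gamma-1)d\varepsilon_j-\sum_{1\le i\le j-f}\delta_{j-i}^{p^i}d\varepsilon_i.$$
Pass to $\bar G$-coinvariants. The equations with $j\le f$ give the basis of Proposition 3.4. Since $\delta_f$ is a unit, those with $j=f+1,\dots,m$ successively give the $dz_i$ and $d\varepsilon_i$.

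So the map on $\Omega$ is surjective, and it is bijective by dimension. Both completed rings are formal power series algebras, with exterior variables if $p$ is odd. The formal inverse function theorem finishes the proof. ∎

### 5.2. A socle class with nonzero transfer

Let $X$ be a filtered $\bar G$-spectrum. Call $s\in\pi_*\operatorname{gr}^tX$ *essential* if its transfer is nonzero in
$$\pi_*(X_{t-r+1}/X_{t+1})^{h\bar G}.$$
If a map of $S/\tau^r$-modules sends $s$ to an essential class, then $s$ is essential.

Let $\mathfrak n\subset\pi_*\mathcal TR$ be generated by the $g\delta_i$ for $i<f$ and the $g\delta_f-\delta_f$. Its image in $K$ is primary to the maximal ideal. Put $j=p^m-p^{m-f}$.

**Proposition 5.2.** *For all large $\nu$, the filtered spectrum $\Gamma_{\mathfrak n}\mathcal TR\otimes S^{2j\rho_{\bar G}}$ has an essential class in the $K$-socle, of degree $2p^\nu-1$ and weight $2n-2pdj$.*

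*Proof.* Regard $\Phi$ as a module over $N(S[\delta_1]\otimes\dots\otimes S[\delta_m])$, where $S[\delta_i]$ is a free $\mathbb E_1$-ring. Let $I_0=I+(\delta_f)$, the ideal of all the $g\delta_i$. Define
$$LX=\operatorname{cofib}(\Gamma_{I_0}X\to\Gamma_IX)=\Gamma_IX[\delta_f^{-1}].$$

**Step 1: a class at the origin.** Let $\Gamma P_{\le m}$ be the stable Koszul complex on $\delta_1,\dots,\delta_m$. Its top cell is $\prod_i\Sigma^{-1}h_i\delta_i^{-1}$, of degree $-e_m$ and weight $-t_m$, where
$$e_m=2(p^m-1),\qquad t_m=(p-1)\sum_{i\le m}w_i.$$
All other cells have smaller degree and smaller weight.

We have $\Gamma_{I_0}\Phi=\mathcal W(\mathcal M)$ for the filtered bimodule $\mathcal M=\mathbb F^e\otimes_{|P|}\Gamma P_{\le m}$. The top $r$ weights of $\mathcal W(\mathcal M)$ involve only the top $r$ weights of $\mathcal M$. They therefore map to $\mathcal W(\mathcal M_{-t_m-r+1})$. Proposition 4.1 applies to $\Sigma^{e_m}\mathcal M_{-t_m-r+1}$. Hence $\sigma^{p^\nu-1}$ times the top cell is essential in $\Gamma_{I_0}\Phi\otimes S^{e_m\rho_{\bar G}}$.

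**Step 2: lifting along the boundary.** After a triangular change of variables, $I$ defines a coordinate axis. So the top class of $H_*(\Gamma_{I_0}NP_{\le m})$ is the boundary of a socle class $s_0\in H_*(LNP_{\le m})$. Thus $\sigma^{p^\nu-1}s_0$ is essential in $L\Phi\otimes S^{e_m\rho_{\bar G}}$. It has degree $2p^\nu-1$ and weight $-dt_m$.

**Step 3: passing to $\mathcal T'$.** By Proposition 5.1, the cofibre of $\operatorname{gr}L\Phi\to\operatorname{gr}L\mathcal T'$ is
$$\big(\mathbb Z^{tC}/\mathbb Z^{tC}\langle0\rangle\big)\otimes LNP_{\le m}.$$
This is bounded above in each weight. In a fixed interval of $r$ weights, the comparison is therefore an isomorphism on the homotopy of homotopy fixed points in high degrees. For large $\nu$, the image of $\sigma^{p^\nu-1}s_0$ is an essential socle class in $L\mathcal T'\otimes S^{e_m\rho_{\bar G}}$.

**Step 4: removing $P'$.** The ideals $I$ and $(\mathfrak n,g\varepsilon_i)$ have the same radical in $K'$, and $\delta_f'$ is a unit there. Hence, modulo $\tau^r$,
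$$L\mathcal T'\simeq\Gamma_{\mathfrak n}\mathcal TR\otimes N\Gamma P'.$$
Every socle class on the right is the product of a $K$-socle class and the top cell of $N\Gamma P'$. The inclusion of that cell is an equivariant filtered map from $S^{-e_{m-f}\rho_{\bar G}}$, placed in weight $-dt_{m-f}$. So the $K$-socle class is essential. The stated twist and weight follow from
$$e_m-e_{m-f}=2j,\qquad d(t_m-t_{m-f})=2pdj-2n.\qquad∎$$

### 5.3. From the socle to duality

Put $M=M_nR=\Gamma_{\mathfrak m}R$, so that $\pi_*M=\Sigma^{-n}H^n_{\mathfrak m}(\hat A)$. Applying $\Gamma_{\mathfrak m}$ to the filtered ring $R\langle*\rangle$ gives $M\langle*-n\rangle$. We obtain a map
$$M\langle*-n\rangle^{tC}\to\mathcal TR.$$

Modulo $\tau^r$, this map identifies its source with $\Gamma_{\mathfrak n}\mathcal TR$. It suffices to check this on associated gradeds. There we compute $\Gamma_{\mathfrak m}$ using $C$-invariant elements, whose images in $K$ generate an ideal with the same radical as $\mathfrak n$. Tate cohomology commutes with the resulting localizations.

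Put $M'=M\otimes S^{2j\rho_G+2-U}$ and $X=M'[1-r,0]$. Tensoring with $S^U$ does not change the Tate construction. Tensoring with $S^{2j\rho_G}$ changes it by $S^{2j\rho_{\bar G}}$. Moreover,
$$(2n-2pdj)-n+\dim(2j\rho_G+2-U)=0.$$
This equation accounts for the dimension $n+2$ in Theorem A.

Proposition 5.2 now gives a $K$-socle class in the Tate cohomology of $\pi_0M'$ whose transfer to $\pi_{2p^\nu+1}(X^{tC})^{h\bar G}$ is nonzero. That transfer factors through $X^{tG}$.

The spectrum $X$ is a module over $S[0,r-1]$ with trivial action. By the Leibniz rule, $S[0,r-1]^{tG}$ has a unit of degree $2p^\nu$ for large $\nu$. Dividing by it, we obtain a $K$-socle class
$$[s]\in\hat H^{-1}(C;\pi_0M')$$
with nonzero transfer in $\pi_1X^{tG}$. Since $\pi_1X^{hG}=0$, the element $s$ is nonzero in $\pi_0X_{hG}$. Choose $\chi:\pi_0X_{hG}\to\mathbb Q/\mathbb Z$ with $\chi(s)\ne0$.

We claim that $\chi$ is nonzero on the $\hat A$-socle of $\pi_*M'$. By Matlis duality, the graded Pontryagin dual of $\pi_*M'$ is free of rank one over $\hat A$. Its generators are exactly the functionals that are nonzero on the socle.

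This dual has a $C$-invariant generator $\chi_0$. To construct it, compose the boundary
$$H^n_{\mathfrak m}(\hat A)\to H^{n+1}_{(p,A_{>0})}(A)$$
with projection to the top degree, which is a copy of $\mathbb Q_p/\mathbb Z_p$. This functional is invariant up to sign. If $p=2$, multiplication by $x_f$ corrects the sign.

Write $\chi=a\chi_0$ with $a\in\hat A^C$. If $a\in\mathfrak m$, then $a[s]=0$ in Tate cohomology, and so $\chi(s)=\chi_0(as)=0$. Hence $a$ is a unit, which proves the claim.

Now pass to $E=E(\mathbb F_{p^f},\Gamma_0)$. The map $M_nR\to M_nE$ is equivariantly split and preserves socles. The norm of $u$ gives $E\otimes S^{2\rho_G}\simeq E$. So the socle of $\pi_0(\Sigma^{2-U}M_nE)$ has nonzero image in
$$\pi_0\big((\Sigma^{2-U}M_nE)[1-r,0]\big)_{hG}.$$
This holds for every $r$. Homotopy orbits commute with the colimit of the connective covers, so
$$\operatorname{soc}\pi_0(\Sigma^{2-U}M_nE)\longrightarrow\pi_0(\Sigma^{2-U}M_nE)_{hG}\quad\text{is nonzero.}\tag{5.1}$$

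An algebraic extension $k\subset k'$ tensors both sides of (5.1) with the faithfully flat $W(k)$-algebra $W(k')$. Section 2 showed that every pair $(\Gamma,G)$ becomes $(\Gamma_0,G)$ over $\bar{\mathbb F}_p$. Therefore (5.1) holds for every $E$ and $G$ in Theorem A.

Choose a character of the target of (5.1) that is nonzero on the socle. It defines an equivariant map $S^{2-U}\to I_nE$. By Matlis duality, its underlying class generates the free $E_*$-module $\pi_*I_nE$. Its $E$-linear extension $\Sigma^{2-U}E\to I_nE$ is the required equivalence. ∎

## 6. The corollaries

**Proof of Corollary B.** The conditions are necessary by Theorem A. Conversely, put $L'=L^{-1}\otimes_EI_nE$. Then $\pi_*L'\cong E_*$ equivariantly, and Theorem A provides $e\in\pi_0L'^{hG}$ whose underlying class is a generator.

Put $F_0=F\cap\operatorname{Aut}\Gamma$. For $a\in W(k)$, the transfer of $ae$ from $G$ to $F$ has residue
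$$[F_0:G]\operatorname{Tr}_{k/k^F}(\bar a\bar e).$$
This is nonzero for a suitable $a$. So $L'$ has an $F$-equivariant generator. ∎

For Corollary C, let $p$ be odd and $G=C$, so that $d=1$. Let $\lambda$ be a faithful complex character. The Borel spheres of any two such characters are $p$-locally equivalent.

**Lemma 6.1.** *If $E\otimes S^{b(2-\lambda)}\simeq E$ as $C$-equivariant $E$-modules, then $p^f\mid b$.*

*Proof.* Such an equivalence gives a unit of $\mathcal TE$ of weight zero and degree $2b$. Extend scalars to $\bar{\mathbb F}_p$. The inclusion of $R$ has equivariant $R$-linear retractions, given by averaging over $\mathbb F_{p^f}^\times$ and applying a linear functional on the Witt vectors. After multiplying by a scalar, we can arrange that the retraction of our class has nonzero residue. It is then a unit of $\mathcal TR$.

Take $r=w_f+1$ and $m=f$ in Section 5. Multiplication by weight-zero units preserves essential socle classes. The same holds for multiplication by $\sigma^{p^\nu}$ when $\nu$ is large. If $p^f\nmid b$, then $-p^{f-1}$ is a multiple of $b$ modulo $p^\nu$. So $\sigma^{p^\nu-1-p^{f-1}}s_0$ would be essential in $L\Phi$. We show that it is not.

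Since $d=1$, the ring $|P|$ acts on $\mathbb F$ through its augmentation. Put $\Phi_i=\mathbb F\otimes_{|P_i|}P_i$. With tensor products of these factors taken over $\mathbb F$,
$$L\Phi=\bigotimes_{i<f}\Gamma_{\delta_i}\Phi_i\ \otimes\ \Phi_f[\delta_f^{-1}]\ \otimes\ \big(\mathbb F\otimes_{|P_{>f}|}S\big).$$
The associated graded of $\Phi_i$ is free over $H_*P_i$ on the classes $\sigma^{ap^{i-1}}$ of length $a$, for $0\le a<p$. Our class is a product of three kinds of factors: top-weight classes for $i<f$, a class from the last factor, and $\sigma^{(p-2)p^{f-1}}h_f\delta_f^{-1}$. The first two kinds lift to filtered classes.

The length $p-1$ part of $\Phi_f$ has just two graded classes: $\sigma^{(p-1)p^{f-1}}$ in weight $0$, and $\sigma^{(p-2)p^{f-1}}h_f$ in weight $w_f$. The underlying spectrum of $\Phi_f$ is $\mathbb F$, concentrated in length zero. So the second class lifts to a filtered class killed by $\tau^{w_f}$. The product is then also killed by $\tau^{w_f}=\tau^{r-1}$, and it is not essential. ∎

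**Proof of Corollary C.** Let $DE$ be the $K(n)$-local Spanier–Whitehead dual, so that $I_nE\simeq DE\otimes I_nS$. By [BGHS], $DE\simeq E\otimes S^{-\mathrm{ad}}$ equivariantly for $C$, where $\mathrm{ad}$ is a real form of the conjugation representation on $\operatorname{End}(\Gamma)[1/p]$. By [BBGS], $E\otimes S\langle\det\rangle\simeq E$ equivariantly for $C$.

The representation $\mathrm{ad}$ has dimension $n^2$. Its fixed part is the centralizer of $\mathbb Q_p(\zeta_p)$, of dimension $f^2(p-1)$. Theorem A therefore gives
$$E\otimes\mathsf P_n\simeq E\otimes S^{2-U+\mathrm{ad}+n-n^2}\simeq E\otimes S^{a_n(2-\lambda)} .$$
Lemma 6.1 proves the divisibility assertion.

It remains to check that $p^f\nmid a_n$. For $f=1$ and $f=2$, we have $2a_n\equiv-1$ and $2a_n\equiv-8\pmod p$ respectively. For $f\ge3$,
$$0<|2a_n|<f^2(p-1)(p-2)<2p^f.$$
Finally, $|a_n|$ grows quadratically in $f$, so $p^f/\gcd(p^f,a_n)$ tends to infinity. ∎

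## References

* [AB] O. Antolín-Camarena, T. Barthel, *A simple universal property of Thom ring spectra*, J. Topol. 12 (2019).
* [ABG+] V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson, M. Mandell, *Topological cyclic homology via the norm*, Doc. Math. 23 (2018).
* [BBGS] T. Barthel, A. Beaudry, P. Goerss, V. Stojanoska, *Constructing the determinant sphere using a Tate twist*, Math. Z. 301 (2022).
* [BBS] T. Barthel, A. Beaudry, V. Stojanoska, *Gross–Hopkins duals of higher real K-theory spectra*, arXiv:1705.07036.
* [BGHS] A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, *Dualizing spheres for compact p-adic analytic groups and duality in chromatic homotopy*, arXiv:2010.09518.
* [BHSZ] A. Beaudry, M. Hill, X. D. Shi, M. Zeng, *Models of Lubin–Tate spectra via Real bordism theory*, arXiv:2001.08295.
* [BMMS] R. Bruner, J. P. May, J. McClure, M. Steinberger, *$H_\infty$ ring spectra and their applications*, Lecture Notes in Math. 1176 (1986).
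* [BR] E. Belmont, R. Ray, *Towards the $p=3$ Kervaire invariant problem*, arXiv:2507.10157.
* [GKR] S. Galatius, A. Kupers, O. Randal-Williams, *Cellular $E_k$-algebras*, arXiv:1805.07184.
* [GM] J. Greenlees, L. Meier, *Gorenstein duality for Real spectra*, arXiv:1607.02332.
* [GS] J. Greenlees, V. Stojanoska, *Anderson and Gorenstein duality*, arXiv:1705.02664.
* [Ha] M. Hazewinkel, *Formal groups and applications*, Academic Press (1978).
* [He] T. Hewett, *Finite subgroups of division algebras over local fields*, J. Algebra 173 (1995).
* [HG] M. Hopkins, B. Gross, *The rigid analytic period mapping, Lubin–Tate space, and stable homotopy theory*, Bull. Amer. Math. Soc. 30 (1994).
* [HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
* [HLS] D. Heard, G. Li, X. D. Shi, *Picard groups and duality for Real Morava E-theories*, arXiv:1810.05439.
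* [HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).
* [HS] D. Heard, V. Stojanoska, *K-theory, reality, and duality*, arXiv:1401.2581.
* [HSW] J. Hahn, A. Senger, D. Wilson, *Odd primary analogs of Real orientations*, Geom. Topol. 27 (2023).
* [Lu] J. Lurie, *Higher Algebra* (2017).
* [Mo] J. C. Moreno Del Angel, *Duals of higher real K-theories at $p=2$*, arXiv:2410.10726.
* [MR] M. Mahowald, C. Rezk, *Brown–Comenetz duality and the Adams spectral sequence*, Amer. J. Math. 121 (1999).
* [Na] L. Nave, *The Smith–Toda complex $V((p+1)/2)$ does not exist*, Ann. of Math. 171 (2010).
* [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
* [OA] OpenAI, *The Kervaire invariant problem at the prime three*, preprint (2026), github.com/openai/math.
* [St] V. Stojanoska, *Duality for topological modular forms*, Doc. Math. 17 (2012).
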